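\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{mainthm}[subsubsection]{Main Theorem}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\numberwithin{equation}{section}

\newcommand{\nc}{\newcommand}
\nc{\ssec}{\subsection}\nc{\sssec}{\subsubsection}\nc{\on}{\operatorname}
\nc{\ol}{\overline}\nc{\wt}{\widetilde}
\nc{\Zl}{{\mathbb Z_\ell}}\nc{\Ql}{{\mathbb Q_\ell}}\nc{\Fl}{{\mathbb F_\ell}}\nc{\Fq}{{\mathbb F_q}}
\nc{\Qlb}{{\ol{\mathbb Q}_\ell}}\nc{\Flb}{{\ol{\mathbb F}_\ell}}
\nc{\BA}{\mathbb A}\nc{\Gm}{{\mathbb G_m}}
\nc{\Shv}{\on{Shv}}\nc{\Bun}{\on{Bun}}\nc{\Rep}{\on{Rep}}\nc{\Tr}{\on{Tr}}\nc{\Sht}{\on{Sht}}
\nc{\Hom}{\on{Hom}}\nc{\End}{\on{End}}\nc{\Loc}{\on{Loc}}\nc{\LS}{\on{LS}}\nc{\QL}{\on{QLisse}}
\nc{\Frob}{{\on{Frob}}}\nc{\Nilp}{{\on{Nilp}}}\nc{\HL}{{\on{HL}}}\nc{\ins}{\on{ins}}
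\nc{\Sp}{\on{Sp}}\nc{\Vin}{\on{Vin}}\nc{\Hk}{\on{Hk}}\nc{\sing}{\on{SS}}
\nc{\Cc}{\on{C}_c}\nc{\RG}{\on{C}}
\nc{\bA}{\mathbf A}\nc{\bB}{\mathbf B}\nc{\bC}{\mathbf C}\nc{\bD}{\mathbf D}
\nc{\bI}{\mathbf I}\nc{\bL}{\mathbf L}\nc{\bM}{\mathbf M}\nc{\one}{\mathbf 1}
\nc{\CF}{\mathcal F}\nc{\CG}{\mathcal G}\nc{\CH}{\mathcal H}\nc{\CK}{\mathcal K}
\nc{\CM}{\mathcal M}\nc{\CN}{\mathcal N}\nc{\CO}{\mathcal O}\nc{\CP}{\mathcal P}
\nc{\CR}{\mathcal R}\nc{\CS}{\mathcal S}\nc{\CV}{\mathcal V}\nc{\CY}{\mathcal Y}\nc{\CZ}{\mathcal Z}
\nc{\sH}{\mathsf H}\nc{\sR}{\mathsf R}\nc{\sP}{\mathsf P}
\nc{\cG}{{\check G}}\nc{\fg}{\mathfrak g}\nc{\fm}{\mathfrak m}\nc{\fp}{\mathfrak p}

\begin{document}

\title[The integral trace of Frobenius]{Automorphic functions as the trace of Frobenius: integral coefficients and all characteristics}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the trace of Frobenius on the category of Hecke-lisse sheaves on $\Bun_G$, with coefficients in any $\Zl$-algebra, is the homology of the groupoid $\Bun_G(\Fq)$. The traces of Frobenius--Hecke functors are the complexes of shtuka cohomology. The split reductive group $G$, the characteristic $p$ and the prime $\ell\neq p$ are arbitrary. For $\Qlb$-coefficients, and under restrictions on $p$, this is a theorem of Arinkin, Gaitsgory, Kazhdan, Raskin, Rozenblyum and Varshavsky.
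\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

\ssec{Overview}

\sssec{}
Let $X$ be a smooth projective connected curve over $k=\ol{\mathbb F}_q$, defined over $\Fq$, and let $G$ be a split connected reductive group. Arinkin, Gaitsgory, Kazhdan, Raskin, Rozenblyum and Varshavsky proved in \cite{AGKRRV3} that
$$\Tr(\Frob_*,\Shv_\Nilp(\Bun_G))\simeq \on{Funct}_c(\Bun_G(\Fq),\Qlb),$$
and that inserting Hecke functors into this trace gives the cohomology of shtukas.

Their theorem has two restrictions. The coefficients are $\Qlb$, so it does not see congruences between automorphic forms or torsion in the cohomology of shtukas. And the characteristic $p$ must satisfy the conditions of \cite[Sects. 14.4.1 and D.1.1]{AGKRRV1}. Both restrictions remain in the later work of Gaitsgory and Raskin \cite{GR}; see \cite{Ga} for a survey.

\sssec{}
This paper removes both. We prove the trace theorem over $\Zl$, for every $p$ and every $\ell\ne p$.

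\ssec{Formulation of the main result}

\sssec{} \label{sss:HL}
Put $Y:=\Bun_G$. Let $\Shv(-)$ denote ind-constructible $\Zl$-sheaves, and let $\QL(X^I)\subset\Shv(X^I)$ consist of the objects with ind-lisse cohomology sheaves. Let $\cG$ be the dual group over $\Zl$. For a finite set $I$, an object $V\in\Rep(\cG)^{\otimes I}$ and a stack of parameters $\CZ$, there is a Hecke functor
$$\sH_V:\Shv(\CZ\times Y)\to\Shv(\CZ\times Y\times X^I).$$
An object $\CF$ is \emph{Hecke-lisse} if $\sH_V(\CF)\in\Shv(\CZ\times Y)\otimes\QL(X^I)$ for all $I$ and $V$. These objects form a full subcategory $\Shv_\HL(\CZ\times Y)$. For a commutative $\Zl$-algebra $\Lambda$, let $\Shv_\HL(Y,\Lambda)$ be the category of $\Lambda$-modules in $\Shv_\HL(Y)$.

\begin{mainthm} \label{t:A}
For every $\Lambda$, the category $\Shv_\HL(\Bun_G,\Lambda)$ is dualizable and stable under $\Frob_*$, and the $\Lambda$-linear trace is
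$$\Tr(\Frob_*,\Shv_\HL(\Bun_G,\Lambda))\simeq \Cc(\Bun_G(\Fq),\Lambda)=\bigoplus_{y}\on{C}_*(\on{Aut}(y),\Lambda).$$
\end{mainthm}

The sum is over isomorphism classes in $\Bun_G(\Fq)$, and $\on{C}_*$ is the homology complex of a finite group. So $H^0$ of the trace is the module of finitely supported $\Lambda$-valued automorphic functions. The other cohomology groups vanish if $\ell$ is invertible in $\Lambda$. They do not all vanish if, say, $\Lambda=\Fl$ and $\ell$ divides $|G(\Fq)|$.

\begin{rem}
For $\Lambda=\Qlb$, and under the conditions on $p$ mentioned above, one has $\Shv_\HL=\Shv_\Nilp$ by \cite[Theorems 14.2.4 and 14.4.3]{AGKRRV1}. Thus Theorem \ref{t:A} contains the isomorphism of \cite{AGKRRV3}.

In small characteristic the nilpotent cone can be too large. For $G=SL_2$ and $p=2$, the nilpotent elements of $\fg^*=\mathfrak{gl}_2/k$ form the linear subspace $\mathfrak{sl}_2/k$. By Riemann--Roch, every bundle then has a space of nilpotent Higgs fields of dimension at least $2g-2$, where $g$ is the genus. So $\Nilp$ is not half-dimensional if $g\geq2$.
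\end{rem}

\ssec{Insertion of Hecke functors}

\sssec{}
Let $\Sht_I(V)\in\Shv(X^I)$ be the compactly supported direct image of the Satake sheaf from the stack of shtukas. The functor $\sH_V$ maps $\Shv_\HL(Y)$ to $\Shv_\HL(Y)\otimes\QL(X^I)$, so $\sH_V\circ\Frob_*$ has a trace in $\QL(X^I)$.

\begin{mainthm} \label{t:B}
There is an isomorphism of complexes of $\Zl$-sheaves on $X^I$, natural in $V$,
$$\Tr(\sH_V\circ\Frob_*,\Shv_\HL(\Bun_G))\simeq\Sht_I(V).$$
\end{mainthm}

Traces commute with extension of scalars, so the same holds over any $\Lambda$.

\sssec{}
The geometric input is a categorical K\"unneth formula. This is the step for which singular support was needed in the earlier work, see \cite[Sect. 1.1]{Ga}.

\begin{mainthm} \label{t:C}
For every algebraic stack $\CZ$ over $k$, external product is an equivalence
$$\Shv(\CZ)\otimes\Shv_\HL(\Bun_G)\to\Shv_\HL(\CZ\times\Bun_G).$$
\end{mainthm}

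\ssec{Outline of the proof}

The plan is that of \cite{AGKRRV3}. It needs a spectral projector, the K\"unneth formula, and the lisseness of shtuka cohomology.

\sssec{}
Beilinson's spectral projector is built in \cite{AGKRRV1} from quasi-coherent sheaves on a stack of local systems. Over $\Zl$, the comparison of Hecke actions with actions of such a category is delicate for small $\ell$, cf. \cite[Chapter X]{FS}. We do not use the stack. Instead, we show that in the universal Betti Hecke category lisseness is a support condition over a ring of excursion operators.

\sssec{}
In characteristic zero we prove the K\"unneth formula by the microlocal method of \cite{AGKRRV1}. We then transport it to characteristic $p$ by nearby cycles. The key point is that $\Delta_!\Zl\in\Shv(Y\times Y)$ is a specialization from characteristic zero.

The specialization functor is taken from \cite{GR}. So is the idea of studying the diagonal by a contraction on the Drinfeld--Lafforgue--Vinberg compactification. In \cite{GR} the K\"unneth formula is an input, whereas here it is the output. The sheaf to be specialized needs a correction when the center of $G$ is not smooth.

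\sssec{}
The lisseness of $\Sht_I(V)\otimes\Qlb$ is a theorem of Xue \cite{Xue}, who also announced the integral version. We include a proof of the latter along her lines, and claim no novelty for that statement.

\ssec{Relation to the sheaves-functions dictionary}

For $\Qlb$-coefficients and admissible $p$, the embedding $\Shv_\Nilp(Y)\to\Shv(Y)$ preserves compactness \cite[Theorem 1.1.7]{GR}. This defines a pointwise local term map, which by \cite{AGKRRV3} is the trace isomorphism.

We do not prove this compactness in our generality, and we do not use it. Instead we prove a compatibility that needs no such hypothesis (Theorem \ref{t:LT}). It says that pairing with a constructible Weil sheaf whose dual is Hecke-lisse induces, on the trace, pairing with its function of Frobenius traces.

\ssec{Organization of the paper}

Sect. \ref{s:Hecke} sets up the Hecke action and Sect. \ref{s:proj} constructs the projector. Sects. \ref{s:zero} and \ref{s:Sp} prove the K\"unneth formula. Sect. \ref{s:sht} treats shtukas. The trace is computed in Sect. \ref{s:trace}, and local terms are the subject of Sect. \ref{s:LT}. In Sects. \ref{s:Hecke}--\ref{s:sht} we assume $g\geq1$; genus zero is treated in Sect. \ref{ss:P1}.

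\ssec{Notations and conventions}

\sssec{Higher algebra}
DG categories are presentable and $\Zl$-linear. A \emph{functional} is a continuous functor to complexes of $\Zl$-modules. ``Generated'' means generated under colimits and shifts. A \emph{quotient functor} is one with a fully faithful, possibly discontinuous, right adjoint.

A symmetric monoidal DG category is \emph{rigid} if its unit is compact and it is generated by dualizable objects. Every functional on it then has the form $\Hom(\one,N\otimes-)$.

\sssec{Sheaves}
Stacks are algebraic and locally of finite type. For a scheme $S$ of finite type, $\Shv(S):=\on{Ind}D^b_c(S,\Zl)$; for a stack one takes the limit over smooth charts. We write $\Shv(-,\Lambda)$ for $\Lambda$-modules in $\Shv(-)$. If $\ell$ is nilpotent in $\Lambda$, then $\Shv(S,\Lambda)$ is the derived category of \'etale sheaves of $\Lambda$-modules.

We use the formalism of \cite[Appendix A]{AGKRRV2}, which rests only on the six operations for schemes; see \cite{HRS1} for general coefficients. Thus $\Shv(\CZ)$ is compactly generated, and $f^*$, $f_!$ and $\otimes$ satisfy base change and the projection formula. External product $\Shv(\CZ)\otimes\Shv(\CZ')\to\Shv(\CZ\times\CZ')$ is fully faithful and preserves compactness. We call the objects of its image \emph{decomposable}. Cohomology is denoted $\RG$, and cohomology with compact supports $\Cc$.

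\sssec{Representations}
$\Rep(\cG)$ is the ind-completion of the category of perfect complexes on $B\cG$. A \emph{lattice} is a representation of $\cG$ that is finite and free over $\Zl$.

\section{The Hecke action} \label{s:Hecke}

In this section we characterize Hecke-lisse objects as those annihilated by an ideal of Hecke functors.

\ssec{Lisse sheaves}

\sssec{}
Let $W$ be the ring of Witt vectors of $k$, and $K$ an algebraic closure of its fraction field. Fix a smooth projective lift $X_W$ of $X$ and an isomorphism $K\simeq\mathbb C$. Let $\Sigma$ be the surface $X_W(\mathbb C)$ and $\Gamma$ its fundamental group. In this section and the next, $X$ stands for either $X_k$ or $X_K$, and $\pi$ is its \'etale fundamental group.

A lisse sheaf on $X_k^I$ extends to $X_W^I$. So in both cases a lisse sheaf on $X^I$ gives a local system on $\Sigma^I$. The two have the same cohomology, by smooth and proper base change and the comparison theorem. Hence $\Gamma$ has dense image in $\pi$, and lisse complexes embed fully faithfully into the derived category $\LS(\Sigma^I)$ of $\Zl[\Gamma^I]$-modules. We call the modules so obtained \emph{lisse}.

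\begin{lem} \label{l:lisse}
\emph{(a)} Let $N$ be a $\Gamma^I$-module that is finite over $\Zl$. Suppose that the preimage of some open normal subgroup of $\pi^I$ acts on $N/\ell$ by unipotent operators. Then $N$ is lisse.

\emph{(b)} In each of $\Shv(X^I)$ and $\LS(\Sigma^I)$, the objects with ind-lisse cohomology form the subcategory generated by external products of lisse sheaves.
\end{lem}

\begin{proof}
(a) The preimage acts on $N/\ell$ through a normal $\ell$-subgroup. So it acts trivially on the simple constituents of each $N/\ell^n$, and these are lisse. Lisse modules are closed under extensions, by full faithfulness. Hence all $N/\ell^n$ are lisse, and so is $N$.

(b) Let $\CR$ be the module of continuous functions $\pi\to\Zl$ whose translates span a finite $\Zl$-module. It is a flat ind-lisse sheaf. We claim that $\RG(X,\CR)=\Zl$.

Modulo $\ell$, the claim says that the colimit of $\RG(X',\Fl)$ over connected finite \'etale covers $X'$ is $\Fl$. This holds since $g\geq1$. The sheaf $\CR[1/\ell]$ is injective among ind-lisse $\Ql$-sheaves, so its $H^1$ vanishes. Its $H^2$ is the space of coinvariants. Suppose that an invariant linear form $\varphi$ on $\CR[1/\ell]$ is non-zero on a finite-dimensional subrepresentation $N$. Take a non-zero continuous homomorphism $c:\pi\to\Zl$. The equivariant map $\Ql[c]\to N^*$, $f\mapsto\varphi(f\cdot-)$, is non-zero on the constants, and these lie in every non-zero submodule of $\Ql[c]$. So the map is injective, which is absurd. The claim follows.

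Let $x\in X^I$ be the base point. Evaluation at $1\in\pi^I$ gives a natural map
$$\RG(X^I,\CR^{\boxtimes I}\otimes\CN)\to\CN_x.$$
It is an isomorphism if $\CN$ is lisse and free over $\Zl$ or $\Fl$, because matrix coefficients identify $\CR^{\boxtimes I}\otimes\CN$ with $\CR^{\boxtimes I}\otimes\CN_x$. Both sides are continuous and of finite amplitude. So it is an isomorphism whenever $\CN$ has ind-lisse cohomology. If such an $\CN$ is right orthogonal to all external products of lisse sheaves, the left side vanishes, and $\CN=0$. This proves (b) for $X^I$, and the same argument works on $\Sigma^I$.
\end{proof}

\sssec{}
Put $\bL_I:=\QL(X^I)$. By the lemma, $\bL_I=\QL(X)^{\otimes I}$, and this category is rigid. Its embeddings into $\Shv(X^I)$ and $\LS(\Sigma^I)$ have continuous right adjoints, denoted $r$.

Call $\CM\in\Shv(X^I)$ \emph{negligible} if $r(\CM)=0$. Equivalently, $\RG(X^I,\CM\otimes\CN)=0$ for all lisse $\CN$.

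\ssec{The Ran category and its lisse quotient}

\sssec{}
Let $\bD:\on{fSet}^{\on{op}}\to\on{DGCat}$ be a right-lax symmetric monoidal functor. As in \cite[Sect. 1.4]{AGKRRV3}, the category
$$\underset{(I\to J)\in\on{TwArr}(\on{fSet})}{\on{colim}}\ \Rep(\cG)^{\otimes I}\otimes\bD(J)$$
is symmetric monoidal. We write $\star$ for its product, and $\ins(V,\CM)$ for the image of $V\otimes\CM\in\Rep(\cG)^{\otimes I}\otimes\bD(I)$.

We take for $\bD(J)$ the categories $\Shv(X^J)$, $\bL_J^\vee$ and $\LS(\Sigma^J)^\vee$. The transition functors are direct images in the first case, and duals of inverse images in the others. Denote the results by $\bA$, $\ol\bA$ and $\bB$. Thus $\bA=\Rep(\cG)_{\on{Ran}}$.

The functor $\CM\mapsto\RG(X^J,\CM\otimes-)$ and restriction of functionals are quotient functors $\Shv(X^J)\to\bL_J^\vee\leftarrow\LS(\Sigma^J)^\vee$. They induce symmetric monoidal quotient functors
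$$\bA\to\ol\bA\leftarrow\bB.$$
The kernels $\bI_\bA$ and $\bI_\bB$ are ideals. They are generated by the objects $\ins(V,\CM)$, where $V$ is an external product of lattices and $\CM$ maps to zero in $\bL_I^\vee$.

\begin{lem}
The category $\bA$ is rigid.
\end{lem}

\begin{proof}
The argument is that of \cite[Sect. 11.3]{AGKRRV1}. The transition functors preserve compactness, so the objects $\ins(V,\CM)$ with $V$ and $\CM$ compact are compact generators. The dual of such an object is $\ins(V^\vee,\mathbb D\CM)$. The unit and counit combine those of $V$ with the maps
$$\Delta_*\Zl\to\mathbb D\CM\boxtimes\CM,\qquad \CM\boxtimes\mathbb D\CM\to\Delta_*\omega,$$
and with $\Zl\to\RG(X^I,\Zl)$ and $\RG(X^I,\omega)\to\Zl$. In each triangle identity the map of sheaves on $(X^I)^3$ factors through the small diagonal. There the identity reduces to those for $V$ and for Verdier duality.
\end{proof}

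\ssec{Hecke-lisse objects}

\sssec{}
The Hecke stack classifies points $(x_i)\in X^I$, bundles $\CP,\CP'$, and an isomorphism between them away from the $x_i$. Let $h$ record $\CP$, and let $h'$ record $(\CP',(x_i))$. The integral Satake equivalence \cite{MV} gives sheaves $\CS_V$ on this stack, exact in $V$ and compatible with convolution and fusion. Set
$$\sH_V(\CF):=h'_!(h^*\CF\otimes\CS_V).$$
We normalize so that the trivial representation gives $\CF\boxtimes\Zl$ and fusion is given by $*$-restriction to diagonals.

As in \cite[Sect. 1.5]{AGKRRV3}, these functors define an action $a\mapsto\sH_a$ of $\bA$ on $\Shv(\CZ\times Y)$. The object $\ins(V,\CM)$ sends $\CF$ to the direct image of $\sH_V(\CF)\otimes\CM$ along $X^I$. The action commutes with $*$-pullback and $!$-pushforward in $\CZ$. Hence
\begin{equation} \label{e:kernel}
\sH_a(\CF)\simeq (p_{13})_!(p_{12}^*\CF\otimes p_{23}^*\CK_a),\qquad \CK_a:=\sH_a(\Delta_!\Zl)\in\Shv(Y\times Y).
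\end{equation}

For an $\bA$-module $\bM$, let $\bM^\HL\subset\bM$ be the submodule of objects annihilated by $\bI_\bA$.

\begin{prop} \label{p:HL}
$\Shv_\HL(\CZ\times Y)=\Shv(\CZ\times Y)^\HL$.
\end{prop}

\begin{proof}
The inclusion $\subset$ follows from the definitions. For the converse we use creation and annihilation, as in \cite{Xue}. Let $\CF$ be annihilated by $\bI_\bA$, and let $V\in\Rep(\cG)^{\otimes I}$ be compact. Write $(u,v,w)$ for a point of $(X^I)^3$. For $\CM\in\Shv(X^I\times X^I)$ define objects of $\Shv(\CZ\times Y\times X^I)$ by
$$T(\CM):=p_*\big(\sH_{V\boxtimes V^\vee\boxtimes V}(\CF)\otimes\CM_{v,w}\big),\qquad
T'(\CM):=p_*\big(\sH_V(\CF)_w\otimes\CM_{u,w}\big),$$
where $p$ forgets the legs other than $u$. Restriction to $u=v$, followed by $V\otimes V^\vee\to\one$, gives a natural map $T\to T'$.

Let $\delta$ be the constant sheaf on the diagonal. Then $T'(\delta)=\sH_V(\CF)$. By the triangle identity, $\one\to V^\vee\otimes V$ gives a section of $T(\delta)\to T'(\delta)$.

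We have $T(\CM)=\sH_V(\sH_a\CF)$ with $a=\ins(V^\vee\boxtimes V,\CM)$. So $T$ kills negligible objects, and $T(r\delta)\simeq T(\delta)$. It follows that $\sH_V(\CF)$ is a retract of $T'(r\delta)$. This object lies in $\Shv(\CZ\times Y)\otimes\bL_I$, since $r\delta\in\bL_I\otimes\bL_I$.
\end{proof}

\section{The spectral projector over $\Zl$} \label{s:proj}

In this section we construct an integral form of Beilinson's projector.

\ssec{Statement of the result}

\begin{thm} \label{t:proj}
There is an object $\sR\in\bA$ with the following properties.

\emph{(a)} $\sR\star\bI_\bA=0$.

\emph{(b)} Let $\bM$ be an $\bA$-module whose functionals are jointly conservative. Then the action of $\sR$ on $\bM^\HL$ is isomorphic to the identity, compatibly with $\bA$-linear functors.
\end{thm}

Part (b) applies to compactly generated modules, and to the category of functionals on any module. In particular, $\sP:=\sH_\sR$ is a retraction of $\Shv(\CZ\times Y)$ onto $\Shv_\HL(\CZ\times Y)$.

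\ssec{Lisseness as a support condition}

\sssec{}
By the formal identity \cite[Theorem 1.2.4]{GKRV}, $\bB$ is $\Rep(\cG)^{\otimes\Sigma}$, the colimit over $\Sigma$ of the constant diagram of symmetric monoidal categories. So $\bB$ is rigid. The base point of $\Sigma$ lets us regard a lattice $V$ as an object of $\bB$ with an action of $\Gamma$.

Let $\wt\Gamma\to\Gamma$ be a surjection from a free group of rank $m$. By \cite[Propositions X.3.2 and X.3.3]{FS}, which hold for every $\ell$, the compact objects of $\Rep(\cG)^{\otimes B\wt\Gamma}$ embed fully faithfully into $\on{Perf}(\cG^m/\cG)$. So the rings
$$E:=\CO(\cG^m)^\cG,\qquad E_V:=(\CO(\cG^m)\otimes\End V)^\cG$$
map to $H^0\End_\bB(\one)$ and $H^0\End_\bB(V)$. The group $\wt\Gamma$ acts on $V$ through the tautological map $\wt\Gamma\to E_V^\times$.

The ring $E$ is noetherian \cite{Se}. Each $\gamma\in\wt\Gamma$ is annihilated in $E_V$ by its characteristic polynomial $\chi_\gamma\in E[z]$. Up to sign, the coefficients of $\chi_\gamma$ are the traces $c_i(\gamma):=\on{tr}(\gamma,\wedge^iV)$.

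\sssec{}
Call a monic polynomial in $\Zl[z]$ \emph{unipotent} if it is congruent to a power of $z-1$ modulo $\ell$. Call an ideal $J\subset E$ \emph{admissible} if, for every lattice $V$, there is an open normal subgroup $\pi'\subset\pi$ such that each $\gamma\in\wt\Gamma$ mapping to $\pi'$ satisfies a unipotent polynomial in $E_V/JE_V$.

Admissible ideals are closed under products and under enlargement. So $J$ is admissible if and only if all primes containing it are.

Let $\bB_0\subset\bB$ consist of the objects $N$ such that, for every compact $b$, each element of $H^*\Hom(b,N)$ is killed by an admissible ideal. It is an ideal of $\bB$. It is generated by Koszul objects, which are compact in $\bB$ \cite[Theorem 6.4]{BIK}.

\begin{prop} \label{p:support}
An object $N\in\bB$ lies in $\bB_0$ if and only if $N\star\bI_\bB=0$.
\end{prop}

\begin{proof}
For compact $b$ and lattices $(V_i)_{i\in I}$, consider $\Hom(b,N\star\bigotimes V_i)\in\LS(\Sigma^I)$. The equality $N\star\bI_\bB=0$ says that these objects are killed by all functionals that kill $\bL_I$. Since $r$ is continuous, this means that they lie in $\bL_I$. By Lemma \ref{l:lisse}(b), it means that their cohomology is ind-lisse.

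\medskip

Let $N\in\bB_0$, and let $n$ be a class in this cohomology. It is killed by an admissible ideal $J$. Let $D_i$ be the image of $\Zl[\wt\Gamma]$ in $E_{V_i}/JE_{V_i}$. It satisfies the standard polynomial identity of a matrix algebra. Every $\gamma\in\wt\Gamma$ is integral over $\Zl$ in $D_i$, since a power of it is.

Shirshov's theorem says that a finitely generated algebra with such an identity, in which all words in the generators are integral, is a finite module \cite[Sect. 4.2]{Row}. So each $D_i$ is finite over $\Zl$. The $\Gamma^I$-module generated by $n$ is a quotient of $\bigotimes D_i$. By Lemma \ref{l:lisse}(a) it is lisse.

\medskip

Conversely, suppose that $N\star\bI_\bB=0$. Let $n\in H^*\Hom(b,N)$, and let $\fp$ be a prime containing the annihilator of $n$. We must show that $\fp$ is admissible. Fix a lattice $V$ of rank $d$. Coevaluation gives classes
$$n_i\in H^*\Hom(b,N\star\wedge^iV\star(\wedge^iV)^\vee),\qquad c_i(\gamma)\,n=\on{ev}(\gamma\, n_i),$$
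where $\gamma$ acts on the factor $\wedge^iV$. Each $n_i$ generates a lisse module $N_i$, and $\on{ev}(N_i)\subset En$. Choose $\pi'$ acting trivially on all $N_i/\ell$, and let $\gamma$ map to $\pi'$.

If $\ell\in\fp$, then $c_i(\gamma)\equiv c_i(1)$ modulo $\fp$, so $\chi_\gamma\equiv(z-1)^d$.

If $\ell\notin\fp$, choose a unipotent polynomial $f$ with $f(\gamma)N_1=0$. Then $\on{tr}(\gamma^jf(\gamma),V)\in\fp$ for all $j$. As $E/\fp$ has characteristic zero, $f$ vanishes at every root of $\chi_\gamma$ modulo $\fp$. So $\chi_\gamma$ divides $f^d$ modulo $\fp$.

In both cases $\gamma$ satisfies a unipotent polynomial in $E_V/\fp E_V$.
\end{proof}

\ssec{Proof of Theorem \ref{t:proj}}

\sssec{}
The ideal $\bB_0$ is generated by compact objects of a rigid category. So there is a triangle $e\to\one\to u$ with $e\in\bB_0$ and $u\star\bB_0=0$. The functor $e\star-:\bB\to\bB_0$ is a symmetric monoidal quotient functor, whose kernel is the ideal generated by $u$. By Proposition \ref{p:support} it factors through $\ol\bA$. We obtain a symmetric monoidal quotient functor
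$$\Loc:\bA\to\ol\bA\to\bB_0.$$
Let $\Loc^R$ be its right adjoint. Write $e$ as a filtered colimit of compact objects $b_\nu\in\bB_0$, and set
$$\sR:=\underset{\nu}{\on{colim}}\,\Loc^R(b_\nu).$$
Then $\Loc(\sR)\simeq e$, which is the unit of $\bB_0$.

\sssec{}
Let $b\in\bB_0$ be compact. Its dual $b^\vee$ is also a compact object of $\bB_0$. For compact $a\in\bA$ we have
$$\Hom(\one,\Loc^R(b)\star a)\simeq\Hom(\Loc(a)^\vee,b)\simeq\Hom(b^\vee,\Loc(a)).$$
The outer terms are continuous in $a$, so they agree for all $a$. Thus $\Hom(\one,\sR\star-)$ vanishes on the ideal $\bI_\bA$. Since $\bA$ is rigid, this gives (a).

\sssec{}
The category $\bM^\HL$ is a module over $\ol\bA$, hence over $\bB$. Take $m\in\bM^\HL$ and a functional $\theta$ on $\bM$. The functional $b\mapsto\theta(b\cdot m)$ on $\bB$ has the form $\Hom(\one,N\star-)$, and it vanishes on $\bI_\bB$. So $N\star\bI_\bB=0$, and $N\in\bB_0$ by Proposition \ref{p:support}. Therefore $\theta(u\cdot m)=0$.

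It follows that $u$ acts on $\bM^\HL$ by zero, so the action of $\bA$ factors through $\Loc$. This factorization is functorial, because $\Loc$ is a quotient functor. Now (b) follows from $\Loc(\sR)\simeq e$. \qed

\section{The K\"unneth formula in characteristic zero} \label{s:zero}

In this section the ground field is $K$. For coefficients of characteristic zero the results are in \cite{AGKRRV1}. We follow the method of that paper, and give a proof that also covers torsion coefficients.

\ssec{Statement of the result}

\begin{thm} \label{t:zero}
Let $\CZ$ be a smooth stack over $K$. Every Hecke-lisse object of $\Shv(\CZ\times Y)$ is decomposable.
\end{thm}

\sssec{} \label{sss:SS}
Let $\kappa$ be $\Fl$ or $\Ql$. We use the following facts about a constructible complex $\CF$ of $\kappa$-sheaves on a smooth variety $S$ in characteristic zero \cite{KS,Sa}.

\smallskip

(i) The singular support $\sing(\CF)\subset T^*S$ is closed, conical and of dimension at most $\dim S$. It is the union of the singular supports of the perverse subquotients. It is compatible with smooth pullback, closed embeddings, external products and extension of the ground field.

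\smallskip

(ii) The functor $\phi_f$ of vanishing cycles commutes with proper direct image. Let $f(s)=0$. Then $\phi_f(\CF)_s=0$ unless $df(s)\in\sing(\CF)$. If $\CF$ is perverse and $s$ is an isolated point of $df^{-1}(\sing(\CF))$, then $\phi_f(\CF)_s$ is non-zero and, in the perverse normalization, lies in degree $0$.

\smallskip

(iii) If $\CF$ is perverse and $i$ is a non-characteristic embedding of codimension $d$, then $i^!\CF[d]\simeq i^*\CF[-d]$ is perverse.

\smallskip

We also use that the global nilpotent cone $\Nilp\subset T^*Y$ has dimension at most $\dim Y$, see \cite{Gi} and \cite[Appendix D]{AGKRRV1}.

On a quasi-compact stack, each perverse cohomology of an object $\CF$ is the union of its constructible subobjects. Let $\sing(\CF)$ be the union of their singular supports. On a general stack, take the union over quasi-compact opens.

\begin{prop} \label{p:SS}
If $\CF\in\Shv(\CZ\times Y,\kappa)$ is Hecke-lisse, then $\sing(\CF)\subset T^*\CZ\times\Nilp$.
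\end{prop}

\ssec{Proof of Theorem \ref{t:zero}}

\sssec{}
The right adjoint of external product is continuous. It is $\bA$-linear since $\bA$ is rigid, so it preserves Hecke-lisse objects by Proposition \ref{p:HL}. It therefore suffices to show that a Hecke-lisse $\CF$ vanishes if it is right orthogonal to all decomposable objects. Such an $\CF$ satisfies $(\on{id}\times y)^!\CF=0$ for all $y\in Y(K)$. We may replace $\CF$ by $\CF\otimes\kappa$ and apply Proposition \ref{p:SS}.

\sssec{}
Pass to smooth charts $Z\to\CZ$ and $S\to Y$. The cone $N\subset T^*S$ induced by $\Nilp$ has dimension at most $\dim S$. Suppose that $\CF\neq0$ on $Z\times S$. Let $S_0\subset S$ be the smallest closed subset such that $\CF$ is supported on $Z\times S_0$. Shrink $S$ so that $S_0$ is smooth and irreducible, of codimension $c$, and the fibers of $N$ over $S_0$ have dimension at most $c$. Then $\CF$ is the direct image of a non-zero object $\CF_0$ on $Z\times S_0$.

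A covector in $\sing(\CF_0)$ with a non-zero component along $S_0$ would give a fiber of $N$ of dimension at least $c+1$. So $\sing(\CF_0)\subset T^*Z\times\{0\}$. By (iii), for $s\in S_0(K)$ the perverse cohomologies of $(\on{id}\times s)^!\CF_0$ are shifts of the $*$-restrictions of those of $\CF_0$, and restriction is exact on their subquotients. Choose $s$ such that some constructible perverse subobject has a non-zero stalk on $Z\times s$. Then $(\on{id}\times s)^!\CF\neq0$, a contradiction. \qed

\ssec{Proof of Proposition \ref{p:SS}}

\sssec{Step 1}
Identify $\fg^*$ with $\fg$ by an invariant form. Suppose that $\sing(\CF)$ contains a covector $(\zeta,\alpha)$ at $(z,\CP)$, where $\alpha\in H^0(X,\fg_\CP\otimes\Omega_X)$ is not nilpotent at some point $x$. Choose a coordinate $t$ at $x$, trivialize $\CP$ on the formal disc, and write $\alpha=a(t)\,dt$.

Let $a_s\neq0$ be the semisimple part of $a(0)$, and $M$ its centralizer. Since $\on{ad}a(0)$ is invertible on $\fg/\fm$, we can change the trivialization so that $a(t)\in\fm[\![t]\!]$. The form is non-degenerate on the center of $\fm$. So there is a cocharacter $\lambda$ with centralizer $M$ and with $(a_s,d\lambda)\ne0$.

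Let $\CP'$ be the modification of $\CP$ by $t^\lambda$. Then $\alpha$ extends to a Higgs field $\alpha'$ on $\CP'$. Let $\Hk^\lambda$ be the stratum of the Hecke stack containing $w:=(x,\CP,\CP')$. Both $h$ and $h'$ are smooth on it.

\sssec{Step 2}
We record three properties.

\smallskip

(A) At a point $(x_1,\CP_1,\CP'_1)\in\Hk^\lambda$, one has $h^*\alpha_1=h'^*(\alpha'_1,\xi_1)$ for some $\xi_1\in T^*_{x_1}X$ if and only if $\alpha_1=\alpha'_1$ away from $x_1$. The covector $\xi_1$ is then unique. This is Serre duality, since the tangent space with $x_1$ fixed is $H^1(X,\fg_{\CP_1}\cap\fg_{\CP'_1})$.

\smallskip

(B) The covector $\xi$ attached to $(\alpha,\alpha')$ at $w$ is non-zero. Indeed, keep $\CP$ fixed and modify it by $(t-\epsilon)^\lambda$. Pairing with this tangent vector gives $\xi=\pm(a(0),d\lambda)\,dt=\pm(a_s,d\lambda)\,dt$.

\smallskip

(C) The point $w$ is isolated among the points of $\Hk^\lambda$ over $(x,\CP)$ at which $\alpha$ stays regular. Indeed, put $L:=\on{Ad}(t^\lambda)\fg[\![t]\!]=\bigoplus t^i\fg_i[\![t]\!]$, where $\fg_i$ are the weight spaces of $\lambda$. A tangent vector to this locus is the class modulo $L$ of an element $v\in\fg[\![t]\!]$ with $[v,a]\in L$. As $\on{ad}a$ preserves each $\fg_i[\![t]\!]$ and is invertible on it for $i\neq0$, we get $v\in L$. By symmetry, the same holds over $(x,\CP')$ with $\alpha'$.

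\sssec{Step 3}
Choose an affine smooth chart $S\to\CZ\times Y\times X$ and a point $s$ over $(z,\CP',x)$. Let $\eta\in T_s^*S$ be the image of $(\zeta,\alpha',\xi)$. Let $h':\wt S\to S$ be the base change of $\CZ\times\Hk^\lambda$, with its point $w$ and its smooth map $h:\wt S\to\CZ\times Y$.

Choose a finite-dimensional affine space of functions $f$ on $S$ with $f(s)=0$ and $df(s)=\eta$, such that $f\mapsto df(s_1)$ is surjective for all $s_1\neq s$. Extend the ground field and let $f$ be the geometric generic member of this space. Let $C\subset T^*S$ be any constructible set of dimension at most $\dim S$ that is defined over $K$. A dimension count shows that $df^{-1}(C)$ is finite.

For $\CG\in\Shv(\CZ\times Y,\kappa)$, put $\theta(\CG):=\phi_{f\circ h'}(h^*\CG)_w$. Suppose that $\CG$ is constructible and perverse near $(z,\CP)$. Consider the pairs $(w_1,\eta_1)$ with $w_1\in\wt S$, $\eta_1\in T^*_{h'(w_1)}S$ and $h'^*\eta_1\in h^*\sing(\CG)$. They form the base change to $S$ of a stack over $\sing(\CG)\times X$. By (A) and (C), that stack is quasi-finite over $\sing(\CG)\times X$ at $(w,\eta)$, if it contains this point. So near $(w,\eta)$ the set of pairs has dimension at most $\dim S$.

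Hence, near $w$, the characteristic points of $f\circ h'$ for $h^*\CG$ lie over finitely many points of $S$. By (A) and (C), none of those over $s$ is near $w$, except possibly $w$ itself. By (ii), the functor $\theta$ is t-exact up to a fixed shift, and $\theta(\CG)\neq0$ if $(\zeta,\alpha)\in\sing(\CG)$. Therefore $\theta(\CF)\neq0$.

\sssec{Step 4}
Let $V$ be the Weyl module whose Satake sheaf is supported on the closure of $\Hk^\lambda$. This sheaf is constant of rank one on $\Hk^\lambda$. By proper base change, $\phi_f(\sH_V\CF)_s$ is the cohomology of $\phi_{f\circ h'}(h^*\CF\otimes\CS_V)$ on the Schubert variety over $s$. By (A) and (C), the latter sheaf vanishes on a punctured neighborhood of $w$ in that variety. So a shift of $\theta(\CF)$ is a direct summand of $\phi_f(\sH_V\CF)_s$.

But $\sH_V(\CF)$ is built from objects $\CG\boxtimes\CN$ with $\CN$ lisse, and $\xi\neq0$. So $\phi_f(\sH_V\CF)_s=0$, a contradiction. \qed

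\section{Specialization to characteristic $p$} \label{s:Sp}

In this section we deduce Theorem \ref{t:C} from Theorem \ref{t:zero}.

\ssec{The diagonal is a specialization}

\sssec{}
For a stack $\CY$ over $W$, nearby cycles give a continuous functor $\Sp:\Shv(\CY_K)\to\Shv(\CY_k)$. It preserves constructibility and perversity. It commutes with smooth pullback, proper direct image and external products \cite{Il,HS}. For any morphism $f$ there is a base change map $f^*\circ\Sp\to\Sp\circ f^*$.

\begin{thm} \label{t:diag}
The object $\Delta_!\Zl\in\Shv(Y_k\times Y_k)$ lies in the essential image of $\Sp$.
\end{thm}

The proof is in Sect. \ref{ss:diag}. One cannot always specialize the diagonal of $Y_K$. For $G=SL_p$, the central automorphisms form $p$ points over $K$ and only one over $k$.

\ssec{Proof of Theorem \ref{t:C}}

\begin{lem} \label{l:Sp}
Let $\CG\in\Shv(Y_K\times Y_K)$, and let $a$ lie in the ideal $\bI_\bA$ of $X_K$. Then $\sP(\Sp(\sH_a\CG))=0$.
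\end{lem}

\begin{proof}
We may assume that $a=\ins(\boxtimes V_i,\CM)$ with $\CM$ negligible. The specialization of the Satake sheaf of $V_i$ is an equivariant perverse sheaf on the affine Grassmannian over $k$. So it is the Satake sheaf of some $V'_i\in\Rep(\cG)$.

The object $\sH_a\CG$ is obtained from $\CG\boxtimes\CM$ by applying the Hecke correspondence at each leg in turn, and then pushing forward along $X^I$. Each correspondence is proper on the support of its Satake sheaf, and is smooth-locally a product with the affine Grassmannian. The properties of $\Sp$ therefore give
$$\Sp(\sH_a\CG)\simeq\sH_{a'}(\Sp\CG),\qquad a'=\ins(\boxtimes V'_i,\Sp\CM).$$
A lisse sheaf $\CN$ on $X_k^I$ extends to $X_W^I$, and $\RG(X_k^I,\CN\otimes\Sp\CM)=\RG(X_K^I,\CN\otimes\CM)=0$. So $\Sp\CM$ is negligible, and $\sR\star a'=0$.
\end{proof}

\sssec{}
Let $\theta$ be a functional on $\Shv(Y_k\times Y_k)$ that kills decomposable objects. Put $\theta':=\theta\circ\sP\circ\Sp$. By the lemma, $\theta'$ is annihilated by the ideal $\bI_\bA$ of $X_K$. Theorem \ref{t:proj}(b) gives $\theta'\simeq\theta'\circ\sP_K$, where $\sP_K$ is the projector over $K$.

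By Theorem \ref{t:zero}, the values of $\sP_K$ are decomposable. The functors $\Sp$ and $\sP$ preserve decomposable objects. Hence $\theta'=0$, and Theorem \ref{t:diag} gives $\theta(\CK_\sR)=0$.

Since external product has a continuous right adjoint, an object killed by all such $\theta$ is decomposable. As $\CK_\sR\simeq\sP(\CK_\sR)$, we conclude that
\begin{equation} \label{e:KR}
\CK_\sR\in\Shv(Y)\otimes\Shv_\HL(Y).
\end{equation}

Now let $\CF\in\Shv_\HL(\CZ\times Y)$. Then $\CF\simeq\sP(\CF)$, which lies in $\Shv(\CZ)\otimes\Shv_\HL(Y)$ by \eqref{e:kernel} and \eqref{e:KR}. So the fully faithful functor of Theorem \ref{t:C} is essentially surjective. \qed

\ssec{Proof of Theorem \ref{t:diag}} \label{ss:diag}

\sssec{The Vinberg monoid}
We work over $W$. Fix opposite Borel subgroups $B=TN$ and $B^-$. The simple roots identify $T_{\on{ad}}$ with $\mathbb G_m^n\subset\BA^n$. We use the following standard facts; see \cite[Sect. 2]{Sch} over a field and \cite{Zhu,Na} over $\mathbb Z$.

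\smallskip

(V1) There is a flat affine monoid $\Vin$ of finite type, with a homomorphism $v:\Vin\to\BA^n$. Its group of units is $v^{-1}(T_{\on{ad}})=(G\times T)/Z_G$. The second factor $T$ is central, and $v$ restricts on it to the projection $T\to T_{\on{ad}}$.

\smallskip

(V2) The map $v$ has a multiplicative section $s$, equal to $t\mapsto(t^{-1},t)$ on $T_{\on{ad}}$. The map $B^-\times\BA^n\times N\to\Vin$, $(b,a,u)\mapsto b\,s(a)\,u$, is an open embedding.

\smallskip

(V3) The open subscheme $\Vin^\circ:=G\,s(\BA^n)\,G$ is a torsor under the central $T$ over the wonderful compactification of $G_{\on{ad}}$, which is projective.

\smallskip

(V4) Let $P$ be a standard parabolic with Levi subgroup $M$. Let $c_P\in\BA^n$ have coordinate $1$ at the simple roots of $M$ and $0$ at the others. The stabilizer of $e_P:=s(c_P)$ in $G\times G$ is $P\times_MP^-$.

\sssec{}
Put $\CV_P:=P^-\backslash\Vin/P$. By (V2) and homogeneity, the map $P^-\times\BA^n\times P\to\Vin$ is smooth. Its image defines an open substack $\CV_P^\circ\subset\CV_P$. This is the classifying stack of a smooth affine group scheme over $\BA^n$.

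Let $\CY_P$ be the stack of maps $X_W\to\CV_P$ that generically land in $\CV_P^\circ$ on every fiber. It has a map $v:\CY_P\to\BA^n$. The stack $\CY_G$ is the Drinfeld--Lafforgue--Vinberg degeneration. It is quasi-affine and of finite type over $Y\times Y$. Over $T_{\on{ad}}$ it is isomorphic to $Y\times T_{\on{ad}}$, and its fiber over $1$ maps to $Y\times Y$ by the diagonal.

The map $\ol\Delta:\CY_G/T\to Y\times Y$ is representable and proper. We recall the valuative criterion. Let $O$ be a discrete valuation ring with uniformizer $\varpi$. Take two bundles on $X_O$, and a section $\beta$ of the associated twist of $\Vin$ over the generic fiber, generically in $\Vin^\circ$. By (V3), there is a unique cocharacter $\mu$ such that $\varpi^\mu\beta$ extends to the generic point of the special fiber with value in $\Vin^\circ$. Since $\Vin$ is affine and $X_O$ is normal, $\varpi^\mu\beta$ extends to all of $X_O$.

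\sssec{}
The $p$-primary torsion of the character group of $Z_G$ is a direct summand. A splitting gives a finite subgroup $Z'\subset Z_G$ such that $Z'_k$ is infinitesimal and $Z_G/Z'$ is smooth. Let $\rho$ be the composition $T/Z'\to T_{\on{ad}}\subset\BA^n$. Define complexes on the stacks $\CY_P$ by
$$\CF_P:=v^*\rho_!\Zl.$$

The complex $\CF_G$ descends to $\CY_G/T$. Over $k$ the map $T\to T/Z'$ is a universal homeomorphism. So over $k$ the descended complex is the $!$-direct image of $\Zl$ under $Y\to\CY_G/T$, and its image under $\ol\Delta_!$ is $\Delta_!\Zl$. Since $\ol\Delta$ is proper, it suffices to show that the canonical map
$$\CF_{G,k}\to\Sp(\CF_{G,K})$$
is an isomorphism.

This holds over $T_{\on{ad}}$. Indeed, $\CY_G$ is smooth there. The complex $\rho_!\Zl$ is lisse there, because $T/Z'\to T_{\on{ad}}$ is composed of a projection along a split torus and an \'etale isogeny.

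It remains to show that $\Sp(\CF_{G,K})_b=0$ for $b\in\CY_G(k)$ with $v(b)\notin T_{\on{ad}}$. Translating by $T$, we may assume that $v(b)=c_P$ with $P\neq G$.

\sssec{Step 1: a split point}
Let $D\subset X$ be a non-empty finite set outside which $b$ lands in $\CV_G^\circ$. For $x\in D$, let $O_x\subset K_x$ be the completed local ring and its fraction field. After trivializing the two bundles, $b$ gives a point $z_x\in\Vin(O_x)$.

By (V4), the orbit $Ge_PG$ fibers over $G/P\times P^-\backslash G$ with fiber $Me_P$. So $z_x\in G(K_x)e_PG(K_x)$. By the Iwasawa decomposition and (V4), we can change the trivializations so that $z_x=m_xe_P$ with $m_x\in M(K_x)$.

Glue an $M$-bundle by means of the $m_x$, and take the trivial bundle as a second $M$-bundle. The section $e_P$ on $X-D$ and the sections $z_x$ on the discs define a map $X\to M\backslash\ol{Me_P}/M$. It gives a point $b'\in\CY_P(k)$. This point lands in $\CV_P^\circ$ outside $D$, and on the discs its image in $\CV_G$ agrees with $b$.

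\sssec{Step 2: comparison of singularities}
We claim that
\begin{equation} \label{e:stalks}
\Sp(\CF_{G,K})_b\simeq\Sp(\CF_{P,K})_{b'}.
\end{equation}
Let $\hat O$ be the completed local ring of $\BA^n_W$ at the closed point $c_P$. Consider the groupoid $\on{Def}$ of deformations, over artinian $\hat O$-algebras and relative to $\BA^n$, of the maps $\on{Spec}O_x\to\CV_G$ for $x\in D$.

Restriction from deformations of $b$ to $\on{Def}$ is formally smooth. Indeed, on the affine curve $X-D$ and on the punctured discs, a deformation is a torsor under a smooth affine group. Such a torsor lifts along a square-zero extension, and any two lifts are isomorphic. So prescribed lifts on the discs glue to a global lift, by the Beauville--Laszlo theorem. The same argument applies to $b'$ and $\CV_P$. Since $\CV_P\to\CV_G$ is smooth, deformations of $b'$ are also formally smooth over $\on{Def}$.

Thus the completed local rings of smooth charts at $b$ and at $b'$ are both versal for $\on{Def}$. Every versal ring is a power series ring over the minimal one \cite[Tag 06T5]{St}. So, after multiplying the charts by affine spaces, the two rings are isomorphic over $\hat O$. By Artin approximation \cite[Corollary 2.6]{Ar}, the charts have a common \'etale neighborhood over $\BA^n_W$. Both complexes are pulled back from $\BA^n_W$, and \eqref{e:stalks} follows.

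\sssec{Step 3: contraction}
Choose a cocharacter $\lambda$ of $T$ that is central in $M$ and positive on the unipotent radical of $P$. It extends to $\ol\lambda:\BA^1\to\BA^n$ with $\ol\lambda(0)=c_P$. Put $\sigma_t:=s(\ol\lambda(t))$. For $p^-\in P^-$ and $p^+\in P$ we have
$$\sigma_t\,p^-=(\lambda(t)^{-1}p^-\lambda(t))\,\sigma_t,\qquad p^+\sigma_t=\sigma_t\,(\lambda(t)p^+\lambda(t)^{-1}),$$
and both conjugations extend to $t=0$. So $z\mapsto\sigma_tz\sigma_t$ defines a map $\BA^1\times\CV_P\to\CV_P$. It preserves $\CV_P^\circ$, because $s$ is multiplicative. We obtain
$$\on{act}:\BA^1\times\CY_P\to\CY_P,$$
covering $(t,a)\mapsto\ol\lambda(t)^2a$. Over $\Gm$ this is a group action, hence smooth. It is constant on $\BA^1\times\{b'\}$, since $\sigma_t$ commutes with $M$ and $\sigma_te_P=e_P\sigma_t=e_P$.

Let $j:\Gm\to\BA^1$ be the inclusion. The complex $\rho_!\Zl$ is $T$-equivariant and vanishes outside $T_{\on{ad}}$. Hence $\on{act}^*\CF_P\simeq j_!\Zl\boxtimes\CF_P$. The base change map
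$$\on{act}^*\Sp(\CF_{P,K})\to\Sp(\on{act}^*\CF_{P,K})\simeq j_!\Zl\boxtimes\Sp(\CF_{P,K})$$
is an isomorphism over $\Gm$.

Restrict it to $\BA^1\times\{b'\}$, and put $Q:=\Sp(\CF_{P,K})_{b'}$. We get a map from the constant complex $Q$ on $\BA^1$ to $j_!\Zl\otimes Q$, which is an isomorphism over $\Gm$. Every such map is zero, because $\RG(\BA^1,j_!\Zl)=0$. So $Q=0$. \qed

\section{Lisseness of integral shtuka cohomology} \label{s:sht}

From now on the ground field is $k$. In this section we extend Xue's theorem to $\Zl$-coefficients.

\ssec{Statement of the result}

\sssec{}
Let $\on{Gr}:=(\Frob,\on{id}):Y\to Y\times Y$. As in \cite[Sect. 3]{AGKRRV3}, the complex $\Sht_I(V)$ is the $!$-direct image to $X^I$ of $(\on{Gr}\times\on{id})^*\sH_V(\Delta_!\Zl)$. Define a functional on $\bA$ by $\Sht(a):=\Cc(Y,\on{Gr}^*\CK_a)$. By base change,
\begin{equation} \label{e:Sht}
\Sht(\ins(V,\CM))\simeq\RG(X^I,\Sht_I(V)\otimes\CM),\qquad\Sht(\one)\simeq\Cc(Y(\Fq),\Zl).
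\end{equation}

\begin{thm} \label{t:Xue}
$\Sht_I(V)\in\QL(X^I)$. Hence the functional $\Sht$ is annihilated by $\bI_\bA$.
\end{thm}

\sssec{}
Let $V=\boxtimes V_i$ be a product of lattices. The cone of $r\Sht_I(V)\to\Sht_I(V)$ vanishes if it does so after tensoring with $\Qlb$ and with $\Flb$. The first case is the theorem of \cite{Xue}, which has no hypothesis on $p$. So it remains to show that each sheaf
$$\CH_I(V):=H^j(\Sht_I(V)\otimes\Flb)$$
is ind-lisse.

These sheaves are functorial in $V$ and compatible with fusion. After a choice of $\sqrt q$, they carry commuting partial Frobenius isomorphisms $\Phi_i:\Frob_i^*\CH_I(V)\to\CH_I(V)$. These are natural in $V$ and multiplicative under fusion. Their construction in \cite[Sects. 3--4]{La} is geometric and does not depend on the coefficients. We use nothing else about shtukas.

\ssec{Proof of Theorem \ref{t:Xue}}

\sssec{Step 1: the Eichler--Shimura relation}
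Put $\CH:=\CH_I(V)$. Let $x\in X(\mathbb F_{q^d})$ and let $U$ be a lattice. Create two legs $U,U^\vee$ at $x$, apply $\Phi^{\pm d}$ to the first, and annihilate them. This defines V.~Lafforgue's endomorphisms of $\CH$. They commute with each other and with the $\Phi_i$. Let $\CO_\infty$ be the $\Flb$-algebra that they generate.

The operator $\gamma=\Phi_i^{\pm d}$ acts on the restriction of $\CH$ to $\{x_i=x\}$. We claim that it satisfies a monic polynomial with coefficients in $\CO_\infty$. This is \cite[Proposition 7.1]{La} without denominators, cf. \cite{XZ}.

Let $\mu$ and $\delta$ be the product and coproduct maps between $V_i\otimes\wedge^mV_i$ and $\wedge^{m+1}V_i$. Let $\tau$ exchange two copies of $V_i$. On $V_i\otimes\wedge^mV_i$ one has
$$\delta\mu=1-(1\otimes\mu)(\tau\otimes1)(1\otimes\delta).$$
Compose with $1\otimes\gamma$ and take the partial trace over $\wedge^mV_i$, by creation and annihilation. Call the left side $b_m$. Naturality and multiplicativity of $\gamma$ give $b_m=c_m-b_{m-1}\gamma$, where $c_m\in\CO_\infty$ is the operator attached to $U=\wedge^mV_i$. Now $b_0=1$, and $b_m=0$ when $m$ is the rank of $V_i$. This proves the claim.

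\sssec{Step 2: finiteness}
The $\Phi_i$ define an action of $\mathbb Z^I$ on the subsheaves of $\CH$. Let $\CG\subset\CH$ be constructible. By Step 1, for each $i$ and each sign,
$$\CG\subset\sum_{m\geq1}\CO_\infty\cdot\Phi_i^{\pm m}\CG.$$
Indeed, this can be checked on stalks at closed points. As $\CG$ is noetherian, these inclusions involve only finitely many $m$ and a finitely generated subalgebra $\CO\subset\CO_\infty$. Therefore
$$\CG':=\sum_{m\in\mathbb Z^I}\CO\cdot\Phi^m\CG$$
is a finite sum. It is a constructible sheaf of $\CO$-modules with partial Frobenius isomorphisms.

\sssec{Step 3: Drinfeld's lemma}
We claim that every such $\CG'$ lies in $\Shv(X,\Flb)^{\otimes I}$. We use the two parts of Drinfeld's lemma, see \cite[Sect. 8]{La} and \cite{HRS2}. First, a dense open subset of $X^I$ that is stable under all $\Frob_i$ contains $X_0^I$, for a dense open $X_0\subset X$ defined over $\Fq$. Second, if a local system of finite rank on $X_0^I$ has commuting partial Frobenius isomorphisms, then its geometric monodromy factors through $\pi_1(X_0)^I$.

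By the first part, $\CG'$ is locally constant on some $X_0^I$. Its stalk there embeds into the product of its quotients by powers of maximal ideals of $\CO$. By the second part, its monodromy factors through $\pi_1(X_0)^I$. So $\CG'|_{X_0^I}$ is a union of successive extensions of external products. The complement of $X_0^I$ is a finite union of divisors $\{x_i=x\}$, and the claim follows by induction on $|I|$.

Passing to the union over $\CG$, we get $\CH_I(V)\in\Shv(X,\Flb)^{\otimes I}$ for all $I$ and $V$.

\sssec{Step 4: specialization maps}
Let $x\in X(k)$, and let $\eta$ be a geometric generic point specializing to $x$. Specialization is a monoidal natural transformation $\on{sp}:x^*\to\eta^*$. By Step 3, we can take these stalks, and apply $\on{sp}$, in each leg separately.

Fix all legs but one at closed points and omit them from the notation. For a lattice $U$, consider
$$\CH(U)_\eta\to\CH(U\boxtimes U^\vee\boxtimes U)_{\eta,x,x}\overset{\on{sp}}\to\CH(U\boxtimes U^\vee\boxtimes U)_{\eta,\eta,x}\to\CH(U)_x.$$
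The first arrow creates the last two legs, and the third annihilates the first two. Since $\on{sp}$ is monoidal, the triangle identities show that this composition is inverse to $\on{sp}:\CH(U)_x\to\CH(U)_\eta$.

So $\CH$ is ind-lisse on every coordinate curve. Let $r_i$ denote $r$ applied in the $i$-th tensor factor. The cone of $r_i\CH\to\CH$ has zero stalks at all closed points, so it vanishes. This holds for all $i$, hence $\CH$ is ind-lisse. \qed

\section{Calculating the trace} \label{s:trace}

In this section we prove Theorems \ref{t:A} and \ref{t:B}. Put $\bC:=\Shv_\HL(Y)$.

\ssec{Positive genus}

\sssec{}
By Theorem \ref{t:proj}, $\bC$ is a retract of $\Shv(Y)$, so it is dualizable. The functor $\Frob^*$ is an equivalence, with inverse $\Frob_*\simeq\Frob_!$. It permutes the Satake sheaves and preserves $\bL_I$. So $\Frob^*$ and its inverse preserve $\bC$.

For $\CF\in\bC$, the pairings of $\sH_V(\CF)$ with objects of $\bL_I$ have the form $\sH_a(\CF)$, and so lie in $\bC$. Hence $\sH_V(\CF)\in\bC\otimes\bL_I$.

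\begin{thm} \label{t:main}
There is an isomorphism $\Tr(\sH_a\circ\Frob_*,\bC)\simeq\Sht(a)$ of functionals of $a\in\bA$.
\end{thm}

\begin{proof}
The pairing $\Cc(Y,-\otimes-)$ gives a functor $\Shv(Y)\to\bC^\vee$, and hence a functor
$$\Shv(Y)\otimes\bC\to\bC^\vee\otimes\bC=\End(\bC).$$
It sends $\CK$ to the endofunctor $F_\CK(\CF)=(p_2)_!(p_1^*\CF\otimes\CK)$. The trace on $\End(\bC)$ is evaluation. So, naturally in $\CK$,
\begin{equation} \label{e:tr}
\Tr(F_\CK,\bC)\simeq\Cc(Y,\Delta^*\CK).
\end{equation}

By \eqref{e:KR}, the object $\CK_{\sR\star a}\simeq\sH_a(\CK_\sR)$ lies in $\Shv(Y)\otimes\bC$. So does $\CK:=(\Frob\times\on{id})^*\CK_{\sR\star a}$. By \eqref{e:kernel} and Theorem \ref{t:proj}(b), on $\bC$ we have
$$F_\CK\simeq\sH_{\sR\star a}\circ\Frob_!\simeq\sH_a\circ\Frob_*.$$
By \eqref{e:tr}, the trace of this functor is $\Sht(\sR\star a)$.

Finally, $\Sht$ is annihilated by $\bI_\bA$, by Theorem \ref{t:Xue}. Theorem \ref{t:proj}(b), applied to the functionals on $\bA$, gives $\Sht(\sR\star-)\simeq\Sht$.
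\end{proof}

\sssec{}
Take $a=\one$ and extend scalars to $\Lambda$. This gives Theorem \ref{t:A}.

Both sides of Theorem \ref{t:B} lie in the rigid category $\bL_I$. By Theorem \ref{t:main} for $a=\ins(V,\CM)$ and by \eqref{e:Sht}, they define the same functional of $\CM\in\bL_I$. So they are isomorphic. \qed

\ssec{Genus zero} \label{ss:P1}

Let $X=\mathbb P^1$. Every quasi-compact open substack of $Y$ has finitely many points. So the functors $(\on{id}\times y)^!$, for $y\in Y(k)$, are jointly conservative on $\Shv(\CZ\times Y)$. Hence the objects $\CG\boxtimes y_!\Zl$ generate this category, and all its objects are decomposable.

Every $G$-bundle on $\mathbb P^1$ is induced from $\CO(1)$, so it is $SL_2$-equivariant. For a lattice $V$ and points $y,y'$, the complex $(y'\times\on{id})^!\sH_V(y_!\Zl)$ on $\mathbb P^1$ is therefore $SL_2$-equivariant, and lies in $\QL(X)$. Thus $\sH_V$ takes values in $\Shv(Y)\otimes\QL(X)$. Iterating, we get $\bC=\Shv(Y)$, which gives Theorem \ref{t:C}.

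Formula \eqref{e:tr} now applies to every kernel, also with parameters in $X^I$. Applied to the kernel of $\sH_V\circ\Frob_*$, it gives Theorems \ref{t:A} and \ref{t:B}. \qed

\section{Local terms} \label{s:LT}

In this section we relate the isomorphism of Theorem \ref{t:A} to traces of Frobenius on stalks.

\ssec{Statement of the result}

\sssec{}
Let $\Lambda$ be $\Qlb$ or the ring of integers in a finite extension of $\Ql$. Let $\CG\in\Shv(Y,\Lambda)$ be constructible on every chart, with a map $\gamma:\Frob^*\CG\to\CG$. Assume that the Verdier dual $\mathbb D\CG$ is Hecke-lisse.

The functor $L:=\Cc(Y,\CG\otimes-)$ on $\Shv_\HL(Y,\Lambda)$ has the continuous right adjoint $N\mapsto N\otimes\mathbb D\CG$. The map $\gamma$ gives a transformation $L\circ\Frob_*\to L$. By functoriality of traces we get a map
\begin{equation} \label{e:pair}
\Tr(\Frob_*,\Shv_\HL(Y,\Lambda))\to\Lambda.
\end{equation}
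For $y\in Y(\Fq)$, let $[y]$ be the standard generator of $H_0(\on{Aut}(y),\Lambda)$.

\begin{thm} \label{t:LT}
Under the isomorphism of Theorem \ref{t:A}, the map \eqref{e:pair} sends $[y]$ to $\on{tr}(\gamma,\CG_y)$.
\end{thm}

\ssec{Proof of Theorem \ref{t:LT}}

In genus zero put $\sR=\one$. The unit of the adjunction is given by the map of kernels $\Delta_!\Lambda\to\CG\boxtimes\mathbb D\CG$. Apply $\sH_a$ and $\Cc(Y,\on{Gr}^*(-))$ to it. We obtain a map of functionals
$$\Sht(a)\otimes\Lambda\to\theta(a):=\Cc(Y,\Frob^*\CG\otimes\sH_a(\mathbb D\CG)).$$
The map $\gamma$ and the duality pairing give $\theta(\one)\to\Lambda$. By the naturality of \eqref{e:tr}, the map \eqref{e:pair} is the composition
$$\Sht(\sR)\otimes\Lambda\to\theta(\sR)\simeq\theta(\one)\to\Lambda.$$

In positive genus both functionals are annihilated by $\bI_\bA$, and the isomorphism of Theorem \ref{t:proj}(b) is functorial. So in every genus the composition corresponds, under $\Sht(\sR)\simeq\Sht(\one)$, to
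$$\Sht(\one)\otimes\Lambda\to\theta(\one)\to\Lambda.$$
This is the element of $H^0(Y^\Frob,\omega)$ defined by
$$\Delta_!\Lambda\to\CG\boxtimes\mathbb D\CG\to\on{Gr}_*\omega,$$
that is, the Lefschetz--Verdier local term of $(\CG,\gamma)$. Its value at $y$ can be computed on a quasi-compact open substack, and after embedding $\Lambda$ into $\Qlb$. There it equals $\on{tr}(\gamma,\CG_y)$, by the theorem of Gaitsgory and Varshavsky that true and naive local terms of Frobenius agree; see \cite{GV} and \cite[Sect. 6.4]{AGKRRV3}. \qed

\end{document}
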